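\documentclass[a4paper,10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}
\usepackage{enumerate}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PSp}{PSp}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\hh}{\mathrm h}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
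\newtheorem{corollary}[theorem]{Corollary}

\title{A uniform open image theorem at singular moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $(x,y)$ be a point on a non-modular plane curve, with $x$ a singular modulus. André proved that, with finitely many exceptions, the elliptic curve of invariant $y$ has no complex multiplication. We show that its adelic Galois image contains an open subgroup of $\SL_2(\Zh)$ which does not depend on the point. In particular, Serre's uniformity question has a positive answer for these elliptic curves, although their fields of definition have unbounded degree. We prove the same for the fibres above singular moduli of any one-parameter family of abelian varieties with Zariski dense symplectic monodromy. The proof uses the recently announced zero-free half-plane for Dirichlet $L$-functions.
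\end{abstract}

\section{Introduction}

A \textsl{singular modulus} is a value $x=j(\tau)$ of the modular invariant at a quadratic point $\tau$ of the upper half-plane~$\HH$. We write $\Delta$ for its discriminant and $K=\Q(\sqrt\Delta)$. The field $H=K(x)$ is the ring class field of discriminant~$\Delta$. It is abelian over $K$, of degree the class number $h_\Delta$; see \cite{Co89}.

The Diophantine study of these numbers goes back to the following theorem.

\begin{theorem}[André \cite{An98}]
\label{th:andre}
Let $f\in\Qb[X,Y]$ be irreducible, of positive degree in each variable, and not a constant multiple of a modular polynomial $\Phi_N$. Then only finitely many pairs of singular moduli satisfy $f(x,y)=0$.
\end{theorem}

Edixhoven \cite{Ed98} proved this independently under the GRH. Kühne \cite{Ku12} and Bilu, Masser and Zannier \cite{BMZ13} made it effective. Whole families of equations have since been treated: lines by Allombert, Bilu and Pizarro-Madariaga \cite{ABP15}, the equations $ax^m+by^n=c$ and $x^my^n=c$ by Riffaut \cite{Ri19}, and linear relations among powers of several singular moduli by Fowler \cite{Fo26}.

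Theorem \ref{th:andre} says that, if $f(x,y)=0$ and $x$ is a singular modulus of large discriminant, then the elliptic curve of invariant $y$ has no complex multiplication. By Serre's theorem \cite{Se72}, this means that its adelic Galois image is open. It gives no control of this image as $x$ varies. For instance, it does not exclude that these curves have rational isogenies of larger and larger prime degree.

The question makes sense in any dimension. Let $\CC$ be a smooth geometrically irreducible curve over a number field $F\subset\C$, and $A\to\CC$ a principally polarized abelian scheme of relative dimension $g$. We say that $A$ has \textsl{big monodromy} if the image of $\pi_1(\CC(\C))$ is Zariski dense in $\Sp_{2g}$. For $u\in\CC(\Qb)$, the torsion points of the fibre $A_u$ give a representation
\[\rho_u\colon\Gal(\Qb/F(u))\longrightarrow\GSp_{2g}(\Zh).\]
For points of bounded degree, one knows the following.

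\begin{theorem}[Cadoret and Tamagawa \cite{CT13}]
Assume that $A$ has big monodromy. Fix a prime $\ell$ and an integer $d$. There is an open subgroup of $\Sp_{2g}(\Z_\ell)$ contained in the $\ell$-adic image of $\rho_u$ for all but finitely many points $u$ of degree at most $d$.
\end{theorem}

Ellenberg, Hall and Kowalski \cite{EHK12} proved a similar statement modulo each sufficiently large prime $\ell$. In both results the finite set of exceptions depends on $\ell$. Zywina \cite{Zy23} treats all primes at once, for a set of rational points of density one on a rational base.

We show that, above singular moduli, a single finite set of exceptions serves for all primes. Denote by $\Omega(M)$ the kernel of $\Sp_{2g}(\Zh)\to\Sp_{2g}(\Z/M\Z)$.

\begin{theorem}
\label{th:main}
Let $A\to\CC$ have big monodromy, and let $t\in F(\CC)$ be non-constant. If $g=1$, assume that $\Phi_N(t,j(A))\ne0$ in $F(\CC)$ for every $N$. Then there is an integer $M\ge1$ such that
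\[\rho_u\bigl(\Gal(\Qb/F(u)^{\mathrm{ab}})\bigr)\supset\Omega(M)\]
for all but finitely many of the points $u\in\CC(\Qb)$ at which $t(u)$ is a singular modulus.
\end{theorem}

The extra hypothesis for $g=1$ is necessary, and it is exactly that of André. We obtain a strengthening of his theorem for every curve to which it applies.

\begin{corollary}
\label{cor:andre}
Let $f\in F[X,Y]$ be as in Theorem \ref{th:andre}. There is an integer $M\ge1$ with the following property. For all but finitely many solutions of $f(x,y)=0$ in which $x$ is a singular modulus, the Galois image of any elliptic curve over $F(x,y)$ of invariant $y$ contains $\Omega(M)$. In particular, its image modulo $\ell$ contains $\SL_2(\F_\ell)$ for every prime $\ell\nmid M$.
\end{corollary}

This covers each of Riffaut's equations $ax^m+by^n=c$ with $abc\ne0$.

\begin{corollary}
\label{cor:mt}
For all but finitely many of the points $u$ in Theorem \ref{th:main}, the abelian variety $A_u$ has geometric endomorphism ring $\Z$, it satisfies the Mumford--Tate conjecture, and its torsion over $F(u)^{\mathrm{ab}}$ is killed by $M$.
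\end{corollary}

For example, let $q\in\Qb[X]$ be separable of degree $2g\ge4$. The Jacobians of the curves $Y^2=(X-t)q(X)$ have big monodromy \cite[§10.1]{KS99}. So these conclusions hold when $t$ is any singular modulus outside a finite set.

We have not obtained any uniformity in the family. In particular, in contrast with \cite{Ri19}, the exponents $m,n$ and the coefficients $a,b,c$ must be fixed. Nor does our method say anything on Serre's question over a fixed number field, since it needs many conjugates. The proof depends on one recent preprint, stated as Theorem \ref{th:qrh}. It is a special case of the GRH, and it is used only in Lemma \ref{lem:primes}.

Here is the idea. If the image of $\rho_u$ is small, then $x=t(u)$ lifts to some cover of the $t$-line, over $H$ or a small extension of it. The conjugates of the lift are numerous and have small height, so the arithmetic Hodge index theorem prevents them from concentrating at a prime. On covers of large degree, we show that they do concentrate at a prime which is inert in $K$. On covers of small degree we use a split prime, and we amplify the concentration along a chain of about $\log\log|\Delta|$ isogenies.

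Several ingredients have a history. Small split primes were used in this subject by Edixhoven \cite{Ed98}. Frobenius congruences and small residue fields were used to bound heights by Amoroso and Dvornicich \cite{AD00} and by Bombieri and Zannier \cite{BZ01}. Applying the Hodge index theorem to Green functions of discs is an idea of Bost \cite{Bo99}. The use of $\SL_2(\Z[1/r])$ to compare a modular function with its translates goes back to Serre; see \cite[§4]{CDT25}. Proposition \ref{prop:cover} is an analogue of the cyclotomic irreducibility theorem of Dvornicich and Zannier \cite{DZ07}.

\section{Preliminaries and main lemmas}

Throughout, $x$ is a singular modulus, $\Delta,K,H$ are as above, and $\LL=\log|\Delta|$. We denote by $\hh$ the absolute logarithmic height. The symbol $o(1)$ refers to $|\Delta|\to\infty$. By Siegel's theorem, $h_\Delta=|\Delta|^{1/2+o(1)}$. If two elliptic curves with invariants $j_1,j_2$ are linked by an isogeny of degree $N$, then \cite{Pa19}
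\begin{equation}
\label{eq:isog}
|\hh(j_1)-\hh(j_2)|\ll\log 2N.
\end{equation}

\subsection{Small primes and the height of a singular modulus}

\begin{theorem}[OpenAI \cite{OAI26}]
\label{th:qrh}
No Dirichlet $L$-function vanishes in the half-plane $\operatorname{Re}s>7/8$.
\end{theorem}

\begin{lemma}
\label{lem:primes}
We have $\hh(x)\ll\LL^3$. Moreover, fix $c\ge20$ and put $X=\LL^c$. Among the primes in $(X/2,X]$, those which do not divide $\Delta$ and split in $K$ have proportion $1/2+o(1)$. The same holds for the inert ones.
\end{lemma}

\begin{proof}
Let $\chi$ be the character of $K$. Theorem \ref{th:qrh} and the explicit formula give
\[\sum_{X/2<p\le X}\chi(p)\log p\ll X^{7/8}\LL^2=o(X).\]
Since $\Delta$ has $O(\LL)$ prime divisors, the assertions on primes follow.

By \eqref{eq:isog}, it suffices to bound $\hh(x)$ when $\Delta$ is fundamental. The conjugate $x'$ attached to a reduced form with first coefficient $a$ satisfies $\log|x'|\le9|\Delta|^{1/2}/(2a)$, by \cite[Lemma 2.3]{Ri19}. The number of these forms is at most the number of divisors of $a$. Hence $h_\Delta\hh(x)\ll|\Delta|^{1/2}\LL^2$. As there is no exceptional zero, $h_\Delta\gg|\Delta|^{1/2}/\LL$.
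\end{proof}

\subsection{Supersingular reductions of the conjugates}

The next lemma is a weak form of a known equidistribution theorem, see \cite{Mi04}. We recall the argument, since the prime varies and $\Delta$ need not be fundamental.

\begin{lemma}
\label{lem:ss}
Let $|\Delta|$ be large, and let $5\le p\le\LL^{20}$ be a prime inert in $K$, with $p\nmid\Delta$. Fix a place of $\Qb$ above $p$. Then every supersingular invariant is the reduction of at least $h_\Delta/p$ conjugates of $x$.
\end{lemma}

\begin{proof}
Consider the real vector space with orthogonal basis the supersingular curves $E$, where $\|[E]\|^2=w_E=|\mathrm{Aut}\,E|/2\le3$. Let $c_\Delta$ be the sum of the reductions of the singular moduli of discriminant $\Delta$, divided by $3$ or $2$ if $\Delta=-3$ or $-4$. Write
\[c_\Delta=\frac{12\deg c_\Delta}{p-1}\sum_E\frac{[E]}{w_E}+c_\Delta^0,\qquad\deg c_\Delta^0=0.\]
It suffices to show that $\|c^0_\Delta\|=o(h_\Delta/p)$.

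Let $\Delta=Df^2$ with $D$ fundamental. By the formula of Gross and Waldspurger \cite{Gr87,CST14}, the square of the norm of the component of $c_D^0$ at a newform $\phi$ of weight $2$ and level $p$ is at most $p^{O(1)}|D|^{1/2}|L(\phi\otimes\chi,1)|$. This central value is at most $p^{O(1)}|D|^{3/8}|\Delta|^{o(1)}$, by \cite{BH08}. Next, the action of the Hecke operators on CM divisors \cite{CU04} gives
\[c_\Delta=\sum_{ab\mid f}\mu(a)\mu(b)\chi(b)\,T_{f/ab}\,c_D.\]
For $n\mid f$, the operator $T_n$ has norm at most $n^{1/2}|\Delta|^{o(1)}$ in degree zero, by Eichler's bound. Altogether, $\|c^0_\Delta\|\le|\Delta|^{7/16+o(1)}$.
\end{proof}

\subsection{Points of small height on a cover of the line}

Let $Z$ be a smooth projective geometrically irreducible curve over a number field $k$, which we enlarge when necessary. Let $\pi\colon Z\to\PP^1$ have degree $N$. For a place $v$ of $k$, we normalize $|\cdot|_v$ to extend the usual absolute value of $\Q_v$, and we put $n_v=[k_v:\Q_v]/[k:\Q]$. We denote by $Z_v$ the analytic curve over $\C_v$, in the sense of Berkovich if $v$ is finite.

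Let $P\in Z(k)$ be a point where $\pi$ is unramified and takes an integral algebraic value. A \textsl{system of radii} at $P$ is a family of numbers $0<\varrho_v\le1$, almost all equal to $1$, such that $\pi$ has an analytic section through $P$ over the disc $|z-\pi(P)|_v<\varrho_v$. We require $\varrho_v\in p^\Q$ if $v\mid p$, and that the section extend to a larger disc if $v\mid\infty$. The image of the section is the \textsl{sheet} of $P$. The \textsl{cost} of the system is $\sum_vn_v\log(1/\varrho_v)$. We put
\[g_{P,v}=\log\frac{\varrho_v}{|\pi-\pi(P)|_v}\quad\text{on the sheet of $P$},\qquad g_{P,v}=0\quad\text{elsewhere on $Z_v$}.\]

\begin{proposition}
\label{prop:hodge}
Let $P_1,\dots,P_d$ be distinct points as above, with $\hh(\pi(P_i))\le h$ and with systems of radii of cost at most $R$. Put
\[\eta=\frac{2(h+1)}N+\frac Rd.\]
\begin{enumerate}[(a)]
\item We have $\sum_vn_v\sum_{i\ne j}g_{P_i,v}(P_j)\le d^2\eta$.
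\item Let $r$ be a prime, and $\Sigma$ a set of places above $r$ with $\sum_{v\in\Sigma}n_v\ge1/2$. Let $\delta\in\Z_{(r)}[T]$ be non-zero modulo $r$, let $b>\deg\delta$ be an integer, and let $\eps\in\Q_{>0}\log r$. For $v\in\Sigma$ put
\[\|\delta(z)\|=\frac{|\delta(z)|_v}{\max\{1,|z|_v\}^b},\qquad U_\eps=\{z\in\PP^1_v:\|\delta(z)\|>\mathrm e^{-\eps}\}.\]
Let $1\le n\le N/4$. Assume that, for each $v\in\Sigma$, there is an open and closed subset $\mathcal U_v$ of $\pi^{-1}(U_\eps)$, of degree at most $n$ over $U_\eps$, which contains at least $d/2$ points $P_i$ satisfying $|\delta(\pi(P_i))|_v=1$. Then
\[\frac{\eps}{32nb}\le\eta.\]
\end{enumerate}
\end{proposition}

\begin{proof}
We use adelic divisors, and divide intersection numbers by $[k:\Q]$. The Hodge index theorem of Faltings and Hriljac states that $\overline D^2\le0$ for every integrable adelic $\Q$-divisor $\overline D$ of degree zero on $Z$; see \cite{YZ17} for this form.

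The pair $\overline P_i=(P_i,(g_{P_i,v})_v)$ is an integrable adelic divisor. Indeed, for almost all $v$ the sheet is a residue disc of a smooth model. At each $v$ the curvature $\mu_{i,v}$ is a probability measure: the uniform measure on the boundary circle of the sheet, or the Dirac mass at its boundary point. Let $\overline L=(\pi^*\infty,(\log^+|\pi|_v)_v)$. Then $\overline L^2=0$, and the induction formula for intersection numbers gives
\begin{gather*}
\overline P_i^2=\sum_vn_v\log\varrho_{i,v}\ge-R,\qquad
\overline P_i\cdot\overline L=\sum_vn_v\int\log^+|\pi|_v\,d\mu_{i,v}\le h+1,\\
\overline P_i\cdot\overline P_j=\sum_vn_v\Bigl(g_{P_i,v}(P_j)+\int g_{P_j,v}\,d\mu_{i,v}\Bigr)\ge\sum_vn_vg_{P_i,v}(P_j)\qquad(i\ne j).
\end{gather*}
The divisor $\overline D=d^{-1}\sum_i\overline P_i-N^{-1}\overline L$ has degree zero, and
\[0\ge\overline D^2\ge\frac1{d^2}\sum_vn_v\sum_{i\ne j}g_{P_i,v}(P_j)-\eta\ge-\eta.\]
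This proves (a).

For (b), consider $\varphi=\log\max\{1,\mathrm e^\eps\|\delta\|\}$ on $\PP^1_v$. It vanishes outside $U_\eps$, and it equals $\eps$ at the Gauss point. On $U_\eps$ its Laplacian is $-b$ times the Dirac mass at the Gauss point. Let $\psi_v$ be $\varphi\circ\pi$ on $\mathcal U_v$ and $0$ elsewhere. This is a continuous piecewise affine function. We regard it as an adelic divisor supported at $v$. Then
\[\psi_v^2\ge-n_vnb\eps,\qquad\psi_v\cdot\overline L\le n_vn\eps,\qquad\psi_v\cdot\overline P_i\ge0.\]
If $P_i\in\mathcal U_v$ and $|\delta(\pi(P_i))|_v=1$, then $\|\delta\circ\pi\|=1$ on the closure of the sheet of $P_i$. This closure is connected, so it lies in $\mathcal U_v$, and $\psi_v\cdot\overline P_i=n_v\eps$. Hence $\psi_v\cdot\overline D\ge n_v\eps/4$. With $\lambda=1/(4nb)$ we obtain
\[0\ge\Bigl(\overline D+\lambda\sum_{v\in\Sigma}\psi_v\Bigr)^2\ge-\eta+\sum_{v\in\Sigma}n_v\Bigl(\frac{\lambda\eps}2-\lambda^2nb\eps\Bigr)\ge-\eta+\frac\eps{32nb}.\qedhere\]
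\end{proof}

We now estimate the cost.

\begin{lemma}
\label{lem:radii}
Assume that $\pi$ is unramified outside $B\cup\{\infty\}$, where $B\subset\Qb$ is finite and does not contain $z=\pi(P)$.
\begin{enumerate}[(a)]
\item There is a system of radii at $P$ of cost $\ll N+\sum_{\beta\in B}(1+\hh(z)+\hh(\beta))$.
\item Assume also that $B\cup\{\infty\}$ extends to an étale divisor of $\PP^1$ over $\Z[1/M]$, and that $Z$ is a compactified geometric component of a finite étale cover of its complement. Then the term $N$ in (a) can be replaced by $(1+\omega(M))\log3N$, where $\omega(M)$ is the number of prime divisors of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_v=\min_{\beta\in B}\min\{1,|z-\beta|_v\}$. We have $\sum_vn_v\log(1/s_v)\le\sum_\beta\hh(z-\beta)$. For $v\mid\infty$ take $\varrho_v=s_v/2$. For $v\mid p$ we use the theorem of Dwork and Robba \cite[Theorem 3.1]{DR79}: an algebraic cover of degree $N$ which is unramified over an open $p$-adic disc splits over this disc if $p>N$, and in all cases over the concentric disc whose radius is smaller by the factor $Np^{1/(p-1)}$. So we can take $\varrho_v=s_v$ if $p>N$, and $\varrho_v\ge s_v/(3N)$ otherwise. This gives (a).

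In (b) we can take $\varrho_v=s_v$ whenever $p\nmid M$. This is clear if $s_v=1$. Otherwise $z$ lies in the residue disc of a unique $\beta\in B$. By Abhyankar's lemma \cite[XIII, §5]{SGA1}, the cover is given over this residue disc by roots of the function $T-\beta$ of order prime to $p$. These roots are analytic for $|T-z|_v<|z-\beta|_v$.
\end{proof}

\subsection{Subgroups of the symplectic group}

We call an element $\gamma$ of $\GSp_{2g}$, or of its adjoint group, \textsl{regular} if it lies in a maximal torus and the values of the roots at $\gamma$ are pairwise distinct and different from $1$. The difference of two distinct weights of the standard representation is always a root. So a regular element of $\GSp_{2g}$ has $2g$ distinct eigenvalues.

\begin{lemma}
\label{lem:nori}
There is an integer $J=J(g)$ with the following property. Let $\ell>J$ be a prime, and let $\Gamma\subset\GSp_{2g}(\F_\ell)$ be a subgroup containing a regular element. Then either $\Gamma\supset\Sp_{2g}(\F_\ell)$, or $\Gamma$ stabilizes a non-empty set of at most $J$ proper non-zero subspaces of $\overline\F_\ell^{\,2g}$.
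\end{lemma}

\begin{proof}
Assume that the second option fails, so that every subgroup of index at most $J$ is absolutely irreducible. By Jordan's theorem, $\ell$ divides $|\Gamma|$. Let $\mathbf S\subset\Sp_{2g}$ be the algebraic group generated by the one-parameter subgroups through the elements of order $\ell$ of $\Gamma$. Its Lie algebra $\mathfrak s\ne0$ is stable under $\Gamma$.

Let $\mathbf T$ be the maximal torus containing the regular element. Then $\mathfrak s$ is the sum of some root spaces and of a subspace of $\mathrm{Lie}\,\mathbf T$. So the stabilizer $\mathbf N$ of $\mathfrak s$ in $\GSp_{2g}$ contains $\mathbf T$ as well as $\Gamma$. It is defined by equations of bounded degree, so it has at most $J$ components if $J$ is large. Hence $\mathbf N^0$ acts irreducibly.

The group $\mathbf N^0$ is generated by $\mathbf T$ and by the root groups of a closed set of roots \cite[§3]{BT65}. By irreducibility, one can pass from any weight to any other through weights, by adding roots of this set. The set being closed, it contains all differences of distinct weights, that is, all roots. Thus $\mathbf N=\GSp_{2g}$ and $\mathbf S=\Sp_{2g}$. By Nori's theorem \cite[Theorem B]{No87}, $\Gamma$ contains all elements of order $\ell$ of $\mathbf S(\F_\ell)$, and these generate $\Sp_{2g}(\F_\ell)$.
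\end{proof}

Recall Serre's lemma \cite{Se00}: for $\ell\ge5$, a closed subgroup of $\Sp_{2g}(\Z_\ell)$ which surjects onto $\Sp_{2g}(\F_\ell)$ is the whole group. Commutator subgroups of profinite groups are always understood to be closed.

\begin{lemma}
\label{lem:glue}
Let $\ell_0$ be large in terms of $g$. Let $M_0$ be a multiple of $4$ whose prime divisors are exactly the primes $\le\ell_0$. Let $\Gamma$ be a closed subgroup of $\GSp_{2g}(\Zh)$. Assume that its reduction modulo $M_0^2$ contains that of $\Omega(M_0)$, and that its reduction modulo every prime $\ell>\ell_0$ contains $\Sp_{2g}(\F_\ell)$. Then $[\Gamma,\Gamma]\supset\Omega(2M_0^2)$.
\end{lemma}

\begin{proof}
Let $\Gamma_1$ and $\Gamma_2$ be the projections of $[\Gamma,\Gamma]$ to $\prod_{\ell\le\ell_0}\Sp_{2g}(\Z_\ell)$ and to $\prod_{\ell>\ell_0}\Sp_{2g}(\Z_\ell)$. By the lemmas of Serre and Goursat, $\Gamma_2$ is the whole product. Its simple quotients are the groups $\PSp_{2g}(\F_\ell)$ with $\ell>\ell_0$. By \cite[Theorem 0.2]{LP11}, none of them is a composition factor of a subgroup of $\GL_{2g}(\F_p)$ with $p\le\ell_0$. So $[\Gamma,\Gamma]=\Gamma_1\times\Gamma_2$.

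For $X,X'\in\mathfrak{sp}_{2g}(\Z)$, the group $\Gamma$ has elements congruent to $1+M_0X$ and $1+M_0X'$ modulo $M_0^2$. Their commutator is congruent to $1+M_0^2[X,X']$ modulo $M_0^3$. The brackets span a lattice containing $2\,\mathfrak{sp}_{2g}(\Z)$. So $\Gamma_1$ contains the congruence subgroup of level $2M_0^2$ of $\prod_{\ell\le\ell_0}\Sp_{2g}(\Z_\ell)$ modulo that of level $M_0^3$. The latter lies in the Frattini subgroup of the former, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{th:main}}

\subsection{Reduction}
\label{ssec:red}

We regard $\CC$ as an irreducible curve over $\Q$, with field of constants $F$. After removing finitely many points, we may assume that $t\colon\CC\to U=\mathbb A^1_\Q\setminus S$ is finite étale, of degree $e$ say. Here $S\subset\Qb$ is finite, stable under Galois, and contains $0$ and $1728$. Choose $N_0$ such that, over $\Z[1/N_0]$, the divisor $S\cup\{\infty\}$ is étale, the cover $t$ is finite étale, and $A$ is a principally polarized abelian scheme. From now on, constants may depend on these data. It suffices to treat the points $u$ for which $x=t(u)$ has large $|\Delta|$. We write $H(u)=HF(u)$, so that $[H(u):H]\le e$, and
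\[\Gamma_u=\rho_u\bigl(\Gal(\Qb/H(u))\bigr).\]

Put $e_0=3$, $e_{1728}=2$, and $e_\beta=1$ for the other $\beta\in S$. The quotient of $\pi_1(U(\C))$ by the $e_\beta$-th powers of the loops around the points $\beta\in S$ is $\PSL_2(\Z)$. Let $\Pi=\pi_1(U_{\Qb})$, and let
\[\Pi^c=\ker\bigl(\Pi\to\SL_2(\Zh)/\{\pm1\}\bigr).\]

Let $\mathcal E$ be an elliptic curve over $U$ with invariant $t$. The joint monodromy of $\mathcal E$ and $A$ is Zariski dense in $\SL_2\times\Sp_{2g}$. Indeed, by Goursat's lemma the only other possibility is that $g=1$ and that the two rational local systems become isomorphic on a finite cover. The two families are then isogenous on a finite cover \cite[§4.4]{De71}, against our hypothesis. By strong approximation \cite{No87}, the closure of the joint monodromy is open in $\SL_2(\Zh)\times\Sp_{2g}(\Zh)$. So the image $\Omega_0$ of $\Pi^c\cap\pi_1(\CC,u)$ in $\Sp_{2g}(\Zh)$ is open, and so is $[\Omega_0,\Omega_0]$. Up to conjugation these groups do not depend on $u$. We fix $\ell_0$ and $M_0$ as in Lemma \ref{lem:glue}, such that
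\[[\Omega_0,\Omega_0]\supset\Omega(M_0).\]

We shall prove the following two statements.

\begin{proposition}
\label{prop:small}
Fix $c\ge1$. If $|\Delta|$ is large enough, then for every integer $M\le\LL^c$ the reduction of $\Gamma_u$ modulo $M$ contains that of $\Omega(M_0)$.
\end{proposition}

\begin{proposition}
\label{prop:big}
There is a constant $c_0\ge1$ such that, if $|\Delta|$ is large enough, then for every prime $\ell>\LL^{c_0}$ the reduction of $\Gamma_u$ modulo $\ell$ contains $\Sp_{2g}(\F_\ell)$.
\end{proposition}

With $c=c_0$, they show that $\Gamma_u$ satisfies the hypotheses of Lemma \ref{lem:glue}. Theorem \ref{th:main} follows, with $M=2M_0^2$.

\subsection{Eliminating small levels}

Proposition \ref{prop:small} comes from a statement on arbitrary covers.

\begin{proposition}
\label{prop:cover}
Fix $c\ge1$, and let $|\Delta|$ be large enough. Let $Y\to U$ be a finite étale cover of degree $n\le\LL^c$, irreducible over $\Q$. Assume that it extends to a finite étale cover over $\Z[1/N_0M]$ for some $M\le\LL^c$. If $Y$ has an $H$-rational point above $x$, then $\Pi^c$ acts on a geometric fibre of $Y$ through an abelian group.
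\end{proposition}

\begin{proof}[Deduction of Proposition \ref{prop:small}]
Let $G$ be the Galois group over $\Q(t)$ of the Galois closure of $F(\CC)(A[M])$. Its order is at most $e!\,M^{4g^2e}\le\LL^{O(c)}$. The point $x$ gives a homomorphism $\Gal(\Qb/H)\to\pi_1(U,x)\to G$. Let $G_x$ be its image. The cover with fibre $G/G_x$ has an $H$-rational point above $x$. By Proposition \ref{prop:cover}, $G_x$ contains the image of $[\Pi^c,\Pi^c]$. Intersecting with the stabilizer of $u$, we see that $\Gamma_u$ contains $[\Omega_0,\Omega_0]$ modulo $M$.
\end{proof}

In the rest of this subsection we prove Proposition \ref{prop:cover}. We assume that $P\in Y(H)$ lies above $x$, and that the action of $\Pi^c$ is \emph{not} abelian. By Lemma \ref{lem:primes}, we can choose a prime $r\nmid\Delta$ which splits in $K$, with
\[\tfrac12\LL^{c+20}<r\le\LL^{c+20}.\]
Thus $r$ exceeds $n$, $M$, $\hh(x)+1$ and any given constant. We put
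\[m=\lceil17\log_2r\rceil,\qquad\text{so that}\qquad2^m\ge r^{17},\qquad r^m=|\Delta|^{o(1)}.\]

\subsubsection{A chain of copies of $Y$}

We first choose an equation for $Y$. Let $\mathcal Y$ be the normalization of $\PP^1_{\Z_{(r)}}$ in $Y$. By Abhyankar's lemma, it is smooth over $\Z_{(r)}$ and its fibres are tame covers of $\PP^1$. Put $\kappa=|S|+1$. By the Hurwitz formula, the pull-back of $\mathcal O(\kappa-1)$ has no $H^1$ on the special fibre.

Take $a\in U(\F_r)$. The fibre of $\mathcal Y$ above $a$ is the spectrum of an étale $\F_r$-algebra of degree $n<r$, which is generated by one element. This element lifts to a section $y$ of $\mathcal O(\kappa)$ on $\mathcal Y$, which we view as a function with poles above $\infty$. Its characteristic polynomial is
\[Q(T,W)=W^n+q_1(T)W^{n-1}+\dots+q_n(T),\qquad q_i\in\Z_{(r)}[T],\quad\deg q_i\le\kappa i.\]
Its discriminant $\delta_Q(T)$ has degree at most $\kappa n^2$ and is non-zero modulo $r$. In particular, $y$ generates the function field of $Y$ over $\Q(t)$, and $Q$ is irreducible over $\Q$.

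Consider the functions $t_i=j(r^i\tau)$, $0\le i\le m$, on the modular curve $Y_0(r^m)$. They generate its function field. The equations
\begin{equation}
\label{eq:chain}
Q(t_i,y_i)=0\qquad(0\le i\le m)
\end{equation}
define a curve which is finite and flat of degree $n^{m+1}$ over $Y_0(r^m)$.

\begin{lemma}
\label{lem:growth}
On every geometric component of the curve \eqref{eq:chain}, the function $t_0$ has degree at least $2^{m+1}r^m$.
\end{lemma}

\begin{proof}
We work in an algebraic closure of the function field of the component. Let $E=\Q(t_0,\dots,t_m)$, and let $L_i$ be the splitting field of $Q(t_i,W)$ over $\Qb(t_i)$. It suffices to show that, for each $i$, the function $y_i$ does not belong to $E_i=\Qb EL_0\cdots L_{i-1}$. Assume that it does.

The Galois closure of $\Qb E/\Qb(t_i)$ has as group a quotient of $\SL_2(\Z/r^m\Z)$, which is generated by elements whose order is a power of $r$. The order of $\Gal(L_i/\Qb(t_i))$ is prime to $r$. So these two extensions are linearly disjoint. Since $\Q$ is algebraically closed in $E$, the polynomial $Q(t_i,W)$ remains irreducible over $E$. As $E_i/E$ is Galois, we get
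\begin{equation}
\label{eq:incl}
L_i\subset E_i.
\end{equation}
If $i=0$, the disjointness shows that $\Pi$ acts trivially on the fibres of $Y$, which is excluded. So $i\ge1$.

\emph{Ramification.} Let $\beta\in S$. There is a point of $Y_0(r^m)$ with $t_i=\beta$ and $t_0,\dots,t_{i-1}\notin S$. Indeed, if $\beta$ is not a singular modulus, the cyclic isogenies from $\beta$ to elements of $S$ have bounded degree, so any point with $t_i=\beta$ will do. If $\beta$ is singular, take for $t_{i-1},\dots,t_0$ a chain along which the conductor is multiplied by $r$ at each step; the conductors of the singular moduli in $S$ are prime to $r$.

At such a point, $E_i/\Qb E$ is unramified and $t_i-\beta$ vanishes to an order dividing $e_\beta$. By \eqref{eq:incl}, the ramification indices of $Y$ above $\beta$ divide $e_\beta$. So the geometric monodromy group of $Y$ is a quotient $G=\PSL_2(\Z)/\mathcal N$, of order prime to $r$.

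\emph{The tree.} The group $\Lambda=\PGL_2^+(\Z[1/r])$ acts on the Bruhat--Tits tree of $\PGL_2(\Q_r)$. It is transitive on the oriented segments of each length, and the stabilizer of the standard vertex $w_0$ is $\PSL_2(\Z)$. For a vertex $w=\gamma w_0$ put $\mathcal N_w=\gamma\mathcal N\gamma^{-1}$, and for a segment $s$ put $\mathcal N_s=\bigcap_{w\in s}\mathcal N_w$. For subgroups $B,B'$ of $\Lambda$, write $B\preceq B'$ if $B\cap\Gamma(r^k)\subset B'$ for some $k$, where $\Gamma(r^k)$ is the principal congruence subgroup. This relation is transitive and invariant under conjugation by $\Lambda$.

The field $L_a$ is a field of modular functions for $\mathcal N_{w_a}$, where $w_a=\operatorname{diag}(r^{-a},1)w_0$. So \eqref{eq:incl} gives
\[\mathcal N_{w_0}\cap\dots\cap\mathcal N_{w_{i-1}}\preceq\mathcal N_{w_i}.\]
By transitivity, the same holds along every oriented segment with $i+1$ vertices. Let $s,s'$ be the two segments obtained by removing one extremity of such a segment. Using both orientations, we get $\mathcal N_s\preceq\mathcal N_{s'}\preceq\mathcal N_s$. Any two segments with $i$ vertices are linked by a sequence of such moves: slide each of them towards an end of the tree, and use the line joining the two ends if they differ. Hence, for any two of them, $\mathcal N_s$ and $\mathcal N_{s'}$ have the same intersection with $\Gamma(r^k)$ for large $k$.

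Fix $s=(w_0,\dots,w_{i-1})$. For large $k$, the finite groups $\Gamma(r^k)/(\Gamma(r^k)\cap\mathcal N_s)$ form a decreasing sequence, which stabilizes at a group $\mathcal K$. By the previous paragraph, $\Lambda$ acts on $\mathcal K$ by conjugation. The group $\SL_2(\Z[1/r])$ has the congruence subgroup property \cite{Se70}, so some congruence subgroup of $\SL_2(\Z)$ acts trivially on $\mathcal K$. The natural map $\mathcal K\to G$ is equivariant for $\SL_2(\Z)$. It is surjective, since $|G|$ is prime to $r$. So this congruence subgroup has central image in $G$. Then $\Pi^c$ acts through an abelian group, a contradiction.
\end{proof}

\subsubsection{The graph of Frobenius}

Put
\[\delta(T)=(T^{r^2}-T)\,\delta_Q(T),\qquad b=\deg\delta+1\le r^3,\qquad\eps_0=r^{-10}\log r,\]
and define $\|\delta\|$ as in Proposition \ref{prop:hodge}.

\begin{lemma}
\label{lem:hensel}
Let $z,w$ lie in a complete algebraically closed valued extension of $\Q_r$. Assume that $Q(z,w)=0$ and $\|\delta(z)\|>\mathrm e^{-\eps_0}$. Then $\Phi_r(z,\cdot)$ has exactly one root $z'$ with $|z'-z^r|\le r^{-1/2}$, and $Q(z',\cdot)$ has exactly one root $w'$ with $|w'-w^r|\le r^{-1/2}$. Both inequalities are strict, and $\|\delta(z')\|=\|\delta(z)\|^r$.
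\end{lemma}

\begin{proof}
The hypothesis gives $|z|\le\mathrm e^{\eps_0}$, so that all roots of $Q(z,\cdot)$ have absolute value at most $\mathrm e^{\kappa\eps_0}$. Hence any polynomial in $z,w$ with coefficients in $\Z_{(r)}$ and degree at most $r^4$ has absolute value at most $r^{o(1)}$. The hypothesis also gives $|z^{r^2}-z|\ge\mathrm e^{-\eps_0}$ and $|\delta_Q(z)|\ge\mathrm e^{-\eps_0}$. The latter implies $|\partial_WQ(z,w)|\ge\mathrm e^{-(1+\kappa n^2)\eps_0}$.

By Kronecker's congruence $\Phi_r(T,T')\equiv(T^r-T')(T-T'^r)\bmod r$, the coefficients of $\Phi_r(z,z^r+X)=\sum_ic_iX^i$ satisfy
\begin{equation}
\label{eq:newton}
|c_0|\le r^{-1+o(1)},\qquad|c_1|=r^{o(1)},\qquad|c_i|\le r^{o(1)}\quad(i\ge2).
\end{equation}
By the Newton polygon, one root has $|X|\le r^{-1+o(1)}$ and all others have $|X|\ge r^{-o(1)}$. This gives $z'$.

For a polynomial $R$ over $\Z_{(r)}$ of degree at most $r^3$, the congruence $R(T^r,W^r)\equiv R(T,W)^r\bmod r$ now yields
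\[|R(z',w^r)-R(z,w)^r|\le r^{-1+o(1)}.\]
With $R=Q$ and $R=\partial_WQ$, we see that the coefficients of $Q(z',w^r+X)$ also satisfy \eqref{eq:newton}. This gives $w'$. With $R=\delta$ we get $|\delta(z')|=|\delta(z)|^r$. Finally, $\max\{1,|z'|\}=\max\{1,|z|\}^r$.
\end{proof}

\subsubsection{The contradiction}

Let $\mathfrak r$ be a prime of $K$ above $r$, and $\sigma\in\Gal(H/K)$ its Frobenius. By the theory of complex multiplication, $x,\sigma x,\dots,\sigma^mx$ are the successive invariants along a cyclic isogeny of degree $r^m$. So every $\theta\in\Gal(H/K)$ gives a point of the curve \eqref{eq:chain}, with
\[t_i=\sigma^i\theta x,\qquad y_i=\sigma^i\theta\,y(P).\]
These coordinates are integral at $r$. Since $H/K$ is abelian, at \emph{every} place $v$ above $\mathfrak r$ they satisfy
\begin{equation}
\label{eq: frob}
|t_{i+1}-t_i^r|_v\le1/r,\qquad|y_{i+1}-y_i^r|_v\le1/r\qquad(0\le i<m).
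\end{equation}
Some geometric component contains $d\ge h_\Delta/n^{m+1}=|\Delta|^{1/2+o(1)}$ of these points. Let $Z$ be its smooth projective model, and lift them to points $P_1,\dots,P_d$ of $Z$. Let $\pi=t_0$. By Lemma \ref{lem:growth}, its degree satisfies
\[2^{m+1}r^m\le N\le|\Delta|^{o(1)}.\]

Let $B$ be the set of invariants linked to an element of $S$ by a cyclic isogeny of degree dividing $r^m$. Then $\pi$ is unramified outside $B\cup\{\infty\}$. The set $B$ is stable under Galois and has $O(r^m)$ elements, so it contains no conjugate of $x$. Its elements have height $O(m\log r)$ by \eqref{eq:isog}. By Lemma \ref{lem:radii}(a), the points $P_i$ have systems of radii of cost $R\le|\Delta|^{o(1)}$.

Let $\Sigma$ be the set of places above $\mathfrak r$, and let $\eps=\eps_0r^{-m}$. For $v\in\Sigma$, let $\mathcal U_v$ be the subset of $\pi^{-1}(U_\eps)$ defined by
\[|t_{i+1}-t_i^r|_v\le r^{-1/2},\qquad|y_{i+1}-y_i^r|_v\le r^{-1/2}\qquad(0\le i<m).\]
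On this set, Lemma \ref{lem:hensel} applies successively to $(t_0,y_0),\dots,(t_{m-1},y_{m-1})$, because $\|\delta(t_i)\|=\|\delta(t_0)\|^{r^i}$. It shows that the inequalities are strict, so that $\mathcal U_v$ is both open and closed. It also shows that $(t_0,y_0)$ determines all other coordinates, so that $\mathcal U_v$ has degree at most $n$ over $U_\eps$.

Since $r$ splits in $K$ and $r\nmid\Delta$, the conjugates of $x$ have distinct reductions at $v$, by Deuring's theorem \cite[Chapter 13]{La87}. So all but at most $b\le d/2$ of the $P_i$ satisfy $|\delta(\pi(P_i))|_v=1$. These lie in $\mathcal U_v$ by \eqref{eq: frob}. Proposition \ref{prop:hodge}(b) now gives
\[r^{-m-15}\le\frac\eps{32nb}\le\frac{\hh(x)+1}{2^mr^m}+\frac Rd\le r^{-m-16}+|\Delta|^{-1/2+o(1)}.\]
This is false for large $|\Delta|$, since $r^m=|\Delta|^{o(1)}$. Propositions \ref{prop:cover} and \ref{prop:small} are proved.

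\subsection{Eliminating big primes}

Fix a prime $\ell_1>\ell_0$. By Proposition \ref{prop:small} and Serre's lemma applied to the commutator subgroup,
\begin{equation}
\label{eq:ladic}
\text{the $\ell_1$-adic image of $\Gamma_u$ contains $\Sp_{2g}(\Z_{\ell_1})$ if $|\Delta|$ is large.}
\end{equation}
By Galois conjugation, this holds for all $e$ geometric points above $x$ of the $\Q$-curve $\CC$. In particular, the geometric endomorphism ring of $A_u$ is $\Z$.

\subsubsection{A supersingular point with regular Frobenius}

Put $\nu=2\,e!\,J!$, with $J$ as in Lemma \ref{lem:nori}. We call a prime $p\nmid N_0$ \textsl{useful} if there is a supersingular invariant $j_p\in U(\F_p)$ such that, for every $\bar u\in\CC(\overline\F_p)$ above $j_p$, the Frobenius of $A_{\bar u}$ over $\F_{p^\nu}$ is regular on the Tate module.

\begin{lemma}
\label{lem:useful}
The useful primes contain a set of natural density $3/4$.
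\end{lemma}

\begin{proof}
Fix a singular modulus $x'$ of discriminant $-q$, where $q\equiv3\bmod4$ is a prime so large that \eqref{eq:ladic} holds above $x'$. Let $V_1,\dots,V_e$ be the rational $\ell_1$-adic Tate modules of the fibres of $A$ above $x'$. The group $\Gal(\Qb/\Q(x'))$ acts on the Lie algebra $\bigoplus_i\mathfrak{sp}(V_i)$. Let $\mathbf G$ be the Zariski closure of its image, over $\Qb_{\ell_1}$. By \eqref{eq:ladic}, $\mathbf G^0$ surjects onto each adjoint group $\PSp(V_i)$. So it is a product of at most $e$ copies of $\PSp_{2g}$.

Fix an index $i$ and a connected component $\mathbf X$ of $\mathbf G$. Let $\mathbf P$ be the factor of $\mathbf G^0$ which maps isomorphically onto $\PSp(V_i)$. Let $a\le e$ be the length of the orbit of $\mathbf P$ under conjugation by an element of $\mathbf X$. For $\gamma\in\mathbf X$, the power $\gamma^a$ acts on $\mathbf P$ as conjugation by some $\xi(\gamma)\in\mathbf P$, because $\mathbf P$ has no outer automorphism. For $s\in\mathbf P$ we have $\xi(\gamma s)=\xi(\gamma)s$, since distinct factors commute. So $\xi\colon\mathbf X\to\mathbf P$ is surjective. Now $\gamma^\nu$ acts on $\mathfrak{sp}(V_i)$ as $\xi(\gamma)^{\nu/a}$. This element is therefore regular on a dense open subset of $\mathbf X$.

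By the $\ell_1$-adic Chebotarev theorem \cite{Se81}, for all primes of $\Q(x')$ outside a set of density zero, the $\nu$-th power of Frobenius is regular on every $V_i$.

Let $p$ be inert in $\Q(\sqrt{-q})$. The class number $h_{-q}$ is odd, so the Frobenius of $p$ in the Hilbert class field is conjugate to complex conjugation. Hence $\Q(x')$ has a prime of degree one above $p$, and $x'$ is supersingular there. So the primes inert in $\Q(\sqrt{-q})$ are useful, outside a set of density zero. It remains to use two different values of $q$.
\end{proof}

By Lemmas \ref{lem:primes} and \ref{lem:useful}, for large $|\Delta|$ there is a useful prime $p\nmid\Delta$ which is inert in $K$, with $\LL^{20}/2<p\le\LL^{20}$. We fix it. The ideal $p\mathcal O_K$ splits completely in $H$. So $p$ is unramified in $H$, with residue fields $\F_{p^2}$.

For the Frobenius of $A_{\bar u}$ over $\F_{p^\nu}$, form the product of all differences between the values of the roots, and between these values and $1$. This is a non-zero element of $\Z[1/p]$, with numerator at most $p^{O(1)}$ by Weil's bounds. So we can choose $c_0\ge44$ such that these Frobenius elements remain regular modulo every prime $\ell>\LL^{c_0}$.

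Let $\ell>\LL^{c_0}$, and assume that the reduction $\Gamma$ of $\Gamma_u$ modulo $\ell$ does not contain $\Sp_{2g}(\F_\ell)$. By Lemma \ref{lem:ss}, $x$ reduces to $j_p$ at some place of $H(u)$. The residue field there is contained in $\F_{p^\nu}$, so $\Gamma$ contains a regular element. By Lemma \ref{lem:nori}, $\Gamma$ stabilizes a non-empty set $\mathcal W$ of at most $J$ proper non-zero subspaces of $A_u[\ell]\otimes\overline\F_\ell$. We derive a contradiction in two cases.

\subsubsection{The case $\log\ell\le|\Delta|^{1/3}$}

Let $Y\to\CC$ be the cover whose fibre at $u$ is the orbit of $\mathcal W$ under $\pi_1(\CC,u)$. It is irreducible over $\Q$, it is finite étale over $\Z[1/N_0\ell]$, and $\mathcal W$ gives a point $P\in Y(H(u))$.

Each geometric component of $Y$ has degree $N$ over $U$ with
\[\ell\le N\le e\,\ell^{4g^2}.\]
Indeed, the geometric monodromy group modulo $\ell$ is $\Sp_{2g}(\F_\ell)$, which is generated by elements of order $\ell$. So it acts trivially on any set with fewer than $\ell$ elements. If the orbit of $\mathcal W$ were that small, this group would fix $\mathcal W$, and then every member of $\mathcal W$, which is absurd.

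Extend each $\theta\in\Gal(H/K)$ to $\Qb$ in some way, and put $P_\theta=\theta P$. These $h_\Delta$ points are distinct, and each is defined over an extension of $H$ of degree at most $e$. By Lemma \ref{lem:radii}(b), they have systems of radii of cost $R\ll\LL^3+\log\ell$. We use the systems constructed in the proof of that lemma.

Let $v$ be a place above $p$. By Lemma \ref{lem:ss}, at least $h_\Delta/p$ of the $P_\theta$ reduce to points of $Y$ above $j_p$. These reductions are rational over the field with $p^{2e!}$ elements. The number of such rational points is at most $B_0=e\,2^{2^{2g}}$. To see this, note that such a point consists of one of the $e$ points $\bar u$, together with a set of at most $J$ subspaces permuted by the Frobenius of this field. Each subspace is then stable under the Frobenius over $\F_{p^\nu}$. The latter has distinct eigenvalues, so it has only $2^{2g}$ stable subspaces.

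By the Cauchy--Schwarz inequality, at least $h_\Delta^2/(B_0p^2)-h_\Delta$ ordered pairs $\theta\ne\theta'$ give points with the same reduction above $j_p$. The cover is étale there. So for such a pair the radius at $v$ is $1$, and $P_{\theta'}$ lies in the sheet of $P_\theta$, in particular on the same geometric component. Since $p$ is unramified in $H$,
\[g_{P_\theta,v}(P_{\theta'})=-\log|\theta x-\theta'x|_v\ge\log p\ge1.\]
This holds at every $v\mid p$. We apply Proposition \ref{prop:hodge}(a) to each geometric component and add the inequalities. This gives
\[\frac{h_\Delta^2}{B_0p^2}-h_\Delta\le\frac{2(\hh(x)+1)}\ell\,h_\Delta^2+Rh_\Delta.\]
After division by $h_\Delta^2$, we obtain $\LL^{-40}\ll\LL^{3-c_0}+|\Delta|^{-1/6+o(1)}$. This is false for large $|\Delta|$.

\subsubsection{The case $\log\ell>|\Delta|^{1/3}$}

We use the following theorem of Masser and Wüstholz \cite{MW95}. Let $A'$ be an abelian variety of dimension $g$ and Faltings height $h'$ over a number field $k$. For every prime $\ell>c_1\max\{[k:\Q],h'\}^{c_2}$, the Galois module $A'[\ell]$ is semisimple, with commutant $\mathrm{End}_k(A')\otimes\F_\ell$. Here $c_1,c_2$ depend only on $g$.

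Take $A'=A_u$. Let $k$ be the extension of $H(u)$ cut out by the stabilizer of a member of $\mathcal W$, enlarged by the $12$-torsion so that $A_u$ is semistable. Then $[k:\Q]\ll h_\Delta$. In a fixed family the Faltings height is bounded above by a multiple of an ample height, so $h'\ll1+\hh(x)$. Thus the theorem applies when $|\Delta|$ is large. Since $\mathrm{End}_k(A_u)=\Z$, the module $A_u[\ell]$ is absolutely irreducible over $k$. This contradicts the choice of $k$.

Proposition \ref{prop:big} is proved, and with it Theorem \ref{th:main}.

\section{Proof of Corollaries \ref{cor:andre} and \ref{cor:mt}}

For Corollary \ref{cor:andre}, let $\CC$ be a sufficiently small smooth open part of the curve $f=0$. Let $t$ be the first coordinate, and $A$ an elliptic curve over $\CC$ whose invariant is the second coordinate. This invariant is not constant, so the monodromy has finite index in $\SL_2(\Z)$. The hypothesis on $f$ is then that of Theorem \ref{th:main}. If $y\ne0,1728$, any elliptic curve over $F(x,y)$ of invariant $y$ is a quadratic twist of the fibre of $A$. The two become isomorphic over $F(x,y)^{\mathrm{ab}}$, and the corollary follows.

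For Corollary \ref{cor:mt}, Theorem \ref{th:main} and the Weil pairing show that every $\ell$-adic image is Zariski dense in $\GSp_{2g}$. So the geometric endomorphism ring is $\Z$. The Mumford--Tate group lies in $\GSp_{2g}$, and by Deligne's theorem \cite{De82} it contains the connected $\ell$-adic monodromy group. So the two groups coincide. Finally, $\Omega(M)$ contains the $M$-th powers of the transvections along the vectors of a symplectic basis. A torsion point fixed by all of them is killed by $M$.

\end{document}
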